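\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\para}[1]{\par\medskip\refstepcounter{equation}\noindent(\theequation)\ \emph{#1}\ }
\theoremstyle{plain}
\newtheorem*{thmone}{Theorem 1}
\newtheorem*{thmtwo}{Theorem 2}
\swapnumbers
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newcommand{\Mb}{\overline{M}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\frS}{\mathfrak{S}}
\newcommand{\Sp}{\mathbf{Sp}^+}
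\newcommand{\CH}{\mathrm{CH}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title{\textbf{Splitting of 2D Field Theories\\ and their Classification in the Chow Ring}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We show that a cohomological field theory splits in every genus, up to an element of Givental's group, whenever its Frobenius algebra splits. No semi-simplicity, grading or flat unit is assumed, and the group element is computed in genus zero. The theorem also holds for theories with values in Chow rings. We then classify the Chow-valued theories of rank one, and conclude that Teleman's classification of semi-simple theories holds modulo rational equivalence. This answers a question of Pandharipande. It follows that Witten's $r$-spin cycles and the Chern classes of Verlinde bundles are tautological in the Chow ring.
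\end{abstract}

\section*{Introduction}

A \emph{cohomological field theory} (CohFT), in the sense of Kontsevich and Manin \cite{KM}, is a system of classes on the moduli spaces of stable curves which factorises at the boundary. Its part of degree zero is a commutative Frobenius algebra $A$; in Gromov--Witten theory this is the quantum cohomology ring. This paper studies how much of the structure of $A$ passes to the whole theory.

\para{The semi-simple classification.}
Teleman \cite{T} proved that a CohFT with $A\cong\bC\times\dots\times\bC$ is obtained from its part of degree zero by the group action introduced by Givental \cite{G}. The proof passes to large genus, where the stability theorems of Harer and of Madsen and Weiss \cite{MW} apply. This imposes two restrictions. The return from large genus requires the handle operator to be invertible, which is equivalent to semi-simplicity. Moreover, the stability theorems are topological, and give no information on rational equivalence.

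\para{What this paper does.}
We prove that \emph{any} decomposition $A=A_1\times\dots\times A_s$ lifts to a decomposition of the theory, up to Givental's action (Theorem~1). Over $\bC$, this reduces the classification of all theories to the case of a local algebra. For the local algebra $\bC$, we complete the classification in the Chow ring. Together, these results lift Teleman's theorem to algebraic cycles (Theorem~2), which settles the question in \cite[\S1.4]{P}. Two consequences are the answer to the question on Witten's class in \cite[\S0.3]{PPZ2}, and the Chow version of the formula of \cite{MOPPZ}, expected there.

We do not classify theories on other local algebras. There, non-tautological classes can occur \cite{PZ}.

\para{Relation to earlier work.}
In genus zero, decompositions without semi-simplicity are known. The spectral decomposition of F-bundles \cite{HYZZ}, which underlies the theory of atoms \cite{KKPY}, is a counterpart of the genus zero part of Theorem~1. In higher genus, Coates, Givental and Tseng \cite{CGT} factor the potential of a toric bundle by localisation, and Janda \cite{J1} describes generically semi-simple theories near a general point of the discriminant, starting from Teleman's theorem. We know of no earlier splitting theorem in higher genus for arbitrary theories. A recent extension of Teleman's theory in another direction, to F-CohFTs, is \cite{BRR}.

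In the Chow ring, Janda \cite{J2} proved Pixton's relations, which had been derived in cohomology from the classification \cite{PPZ1}. That result concerns relations among tautological classes. It does not show that the classes of a given theory are tautological. The sources of our methods are listed in \S\ref{idea}.

\section{Summary of definitions and results}

We work over $\bC$, and all Chow groups are tensored with $\bQ$. Fix a commutative $\bQ$-algebra $\Lambda$. The symbol $H^\bullet$ stands either for the Chow ring or for singular cohomology, with coefficients in $\Lambda$. Cohomology is graded by half the usual degree.

\para{Field theories.}
Let $A$ be a finitely generated projective $\Lambda$-module with a perfect symmetric pairing $\eta$. We allow $A$ to be $\bZ/2$-graded; all structures are then even, and Koszul signs are understood. A \emph{theory} $\Omega$ on $A$ is a system of $\frS_n$-invariant tensors
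\[
\Omega_{g,n}\in H^\bullet(\Mb_{g,n})\otimes (A^*)^{\otimes n},\qquad n\ge1,\quad 2g-2+n>0,
\]
whose pull-backs under the gluing maps are the contractions with $\eta^{-1}$ of $\Omega_{g-1,n+2}$ and of $\Omega_{g',n'+1}\otimes\Omega_{g'',n''+1}$. The rule $\eta(ab,c)=\Omega_{0,3}(a,b,c)$ defines a commutative, associative product, which we assume to have an identity $\one$. The degree zero part $\omega$ of $\Omega$ is again a theory, and $\omega_{g,n}(a_1,\dots,a_n)$ is a linear function of the product $a_1\cdots a_n$.

The unit is \emph{flat} if inserting $\one$ amounts to pull-back under the forgetful map. We do not assume this. We omit $n=0$ because the gluing rules leave $\Omega_{g,0}$ ambiguous, for instance by the class of a point. If the unit is flat, $\Omega_{g,0}$ is determined by its pull-back $\Omega_{g,1}(\one)$.

\para{The group actions.}\label{actions}
Let $\Sp(A)$ be the group of series $R\in\Id+z\,\mathrm{End}(A)[\![z]\!]$ satisfying $R(z)R^*(-z)=\Id$. The class $(R\Omega)_{g,n}$ is a sum over stable graphs $\Gamma$, with weights $1/|\mathrm{Aut}\,\Gamma|$, of push-forwards from the boundary strata. One places $\Omega$ at each vertex, $R^{-1}(\psi_i)$ on the $i$th leg, and
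\[
\frac{\eta^{-1}-\big(R^{-1}(\psi)\otimes R^{-1}(\psi')\big)\eta^{-1}}{\psi+\psi'}
\]
on each edge. For $T\in z^2A[\![z]\!]$, the translated theory is
\[
(T\Omega)_{g,n}(a_1,\dots,a_n)=\sum_{m\ge0}\frac1{m!}\,\pi_*\,\Omega_{g,n+m}\big(a_1,\dots,a_n,T(\psi_{n+1}),\dots,T(\psi_{n+m})\big),
\]
where $\pi$ forgets the last $m$ points. These are left group actions on theories, and they preserve $\omega$ \cite[\S2]{PPZ1}. They apply equally in the Chow ring \cite[\S1.4]{P}.

\para{Splitting.}
Suppose that $A=A_1\times\dots\times A_s$ as an algebra. The factors are then $\eta$-orthogonal. A list of inputs, each taken from one factor, is \emph{mixed} if at least two factors occur. A theory is \emph{split} if it vanishes on all mixed inputs. Equivalently, it is a direct sum $\Omega^1\oplus\dots\oplus\Omega^s$ of theories on the factors.

\begin{thmone}
Let $\Omega$ be a theory, in cohomology or in the Chow ring, whose algebra is a product $A_1\times\dots\times A_s$.
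\begin{enumerate}
\item[(i)] There are theories $\Omega^i$ on the $A_i$ and an $R\in\Sp(A)$ with $\Omega=R\,(\Omega^1\oplus\dots\oplus\Omega^s)$.
\item[(ii)] The element $R$ is unique up to right multiplication by $\prod_i\Sp(A_i)$. It is computed from the genus zero classes of $\Omega$ by the recursion in \S\ref{recursion}.
\item[(iii)] If $\Omega$ is split in genus zero, then it is split in every genus.
\end{enumerate}
\end{thmone}

\para{Semi-simple theories.}
Now take $\Lambda=\bC$.

\begin{thmtwo}
In the Chow ring, as in cohomology, every theory with semi-simple algebra has the form $\Omega=RT\omega$, for a unique pair $R\in\Sp(A)$, $T\in z^2A[\![z]\!]$. The cycle map is therefore a bijection from semi-simple Chow-valued theories to semi-simple CohFTs. If the unit is flat, then $T=z(\one-R^{-1}\one)$, and the formula holds also for $n=0$.
\end{thmtwo}

The cohomological statement is Teleman's. Since $R$ and $T$ are detected in cohomology, every known computation of them remains valid in the Chow ring. This includes the reconstruction of homogeneous theories from genus zero \cite[Theorem~1]{T}.

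\begin{corollary}\label{applications}
\emph{(i)} If $A=A^{ss}\times A'$ with $A^{ss}$ semi-simple and $A'$ arbitrary, then every theory with algebra $A$ has the form $R\,(T\omega^{ss}\oplus\Omega')$, for a theory $\Omega'$ on $A'$.

\emph{(ii)} Witten's $r$-spin cycles lie in the tautological subring of $\CH^\bullet(\Mb_{g,n})$.

\emph{(iii)} The formula of \cite[Theorem~1]{MOPPZ} for the Chern characters of the Verlinde bundles holds in $\CH^\bullet(\Mb_{g,n})$. In particular, their Chern classes are tautological.
\end{corollary}

\para{Example: cubic hypersurfaces.}
Consider the small quantum cohomology, at $q=1$, of a smooth cubic of dimension $n\ge3$. The hyperplane class satisfies $h^{n+1}=27h^2$ and kills the primitive classes \cite{Be}. So $A=\bC^{n-1}\times A'$ is not semi-simple. By Corollary~\ref{applications}(i), the Gromov--Witten classes of the cubic, in all genera and with all insertions, are assembled from $n-1$ copies of the theory of a point and from one theory on $A'$.

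\para{Idea of proof.}\label{idea}
For Theorem~1, we keep the genus fixed and add many marked points, each carrying the identity $e$ of $A_1$. Such a point has no effect when it meets an input from $A_1$, and kills the class when it meets an input from $A_2$. But a high external power of the difference of two points on a curve is rationally equivalent to zero. This forces the mixed classes to vanish. The nilpotence is a relative form of a theorem of Voevodsky and Voisin \cite{Voe,Voi}; we prove it by a Chern class computation of the kind used by Faber \cite{F}. Its use here is modelled on the contractibility of the Ran space \cite{BD}.

For Theorem~2, it remains to show that a homologically trivial \emph{primitive} class vanishes. We present a curve as a branched cover of the line, map it to a ruled surface, and move its image in a linear system, whose Chow groups are trivial. The class is then a sum of contributions from the tails which appear in stable reduction. These depend only on finite jets, so the class depends only on the local monodromies of the cover. It can therefore be tested on cyclic covers, where Chow groups and cohomology agree. For the locality of tails, compare Hassett \cite{H}; for universal local formulas on Hurwitz spaces, Kazarian and Lando \cite{KL}. Branched covers were used to study stable cohomology by Bianchi \cite{Bi}.

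Theorem~1 uses no stability theorem. Theorem~2 uses the rank one case of Teleman's theorem, and through it \cite{MW}.

\section{A vanishing criterion}

In this section $g\ge1$ and $n\ge2$. For a set $S$ of at least two markings, let $D_S$ be the boundary divisor on which exactly the markings in $S$ lie on a rational tail. Put
\[
\delta_{ij}=\sum_{S\ni i,j}D_S,\qquad \zeta_j=\delta_{1,n+j}-\delta_{2,n+j}\in\CH^1(\Mb_{g,n+m})\quad(1\le j\le m).
\]
The divisor $\delta_{ij}$ is pulled back from the space with only the markings $i,j$. Write $M^{rt}_{g,n}$ for the complement of all boundary divisors other than the $D_S$.

\begin{lemma}\label{nilpotence}
For some $m$, the product $\zeta_1\cdots\zeta_m$ vanishes in $\CH^m(M^{rt}_{g,n+m})$.
\end{lemma}

\begin{proof}
Let $U=M^{rt}_{g,n}$. Contracting the rational tails gives a smooth curve $f:C\to U$ with sections $p_1,p_2$. Choose $\ell=\dim U+2g$ and $m=\ell+1$. For $\lambda\in\bZ$, let $L=\cO(\ell p_1+\lambda(p_1-p_2))$. Then $f_*L$ is a vector bundle of rank $\ell+1-g>\dim U$, so its top Chern class is zero.

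On the fibre power $C^m$ over $U$, let $L^{[m]}$ be the rank $m$ bundle with fibres $H^0(L|_{x_1+\dots+x_m})$. Since $\ell<m$, evaluation makes $f_*L$ a sub-bundle of $L^{[m]}$. Hence
\[
0=c_m(L^{[m]})=\prod_{j=1}^m\Big(\ell\,[x_j=p_1]+\lambda\big([x_j=p_1]-[x_j=p_2]\big)-\sum_{i<j}[x_i=x_j]\Big).
\]
This holds for all integers $\lambda$, so the coefficient of $\lambda^m$ vanishes. That coefficient pulls back to $\zeta_1\cdots\zeta_m$ under the contraction $M^{rt}_{g,n+m}\to C^m$.
\end{proof}

\begin{proposition}\label{criterion}
Let $u_m\in H^\bullet(\Mb_{g,n+m})$ be given for all $m\ge0$, and let $\pi$ forget the last point. Suppose that, for every $m\ge1$,
\begin{enumerate}\itemsep0pt
\item[(a)] $u_m$ pulls back to zero under each gluing map whose image is not one of the $D_S$;
\item[(b)] $u_m$ vanishes on $D_S$ whenever $S\ni2,\,n+m$;
\item[(c)] $u_m$ agrees with $\pi^*u_{m-1}$ on $D_S$ whenever $S\ni1,\,n+m$.
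\end{enumerate}
Then $u_0=0$.
\end{proposition}

\begin{proof}
By (b) and (c), $u_m\zeta_m=\pi^*u_{m-1}\cdot\delta_{1,n+m}$. We have $\pi_*\delta_{1,n+m}=1$, and $\zeta_1,\dots,\zeta_{m-1}$ are pulled back by $\pi$. Therefore
\[
\pi_*(u_m\,\zeta_1\cdots\zeta_m)=u_{m-1}\,\zeta_1\cdots\zeta_{m-1}.
\]
So $u_0$ is the push-forward of $u_m\zeta_1\cdots\zeta_m$, for every $m$. For $m$ as in Lemma~\ref{nilpotence}, the class $\zeta_1\cdots\zeta_m$ is a sum of push-forwards under the gluing maps in (a). Its product with $u_m$ vanishes by the projection formula.
\end{proof}

\section{Splitting of field theories}

We now prove Theorem~1. We first treat two factors, $A=A_1\times A_2$, and write $e$ for the identity of $A_1$. The mixed classes will be removed one degree at a time. There are none in degree zero, since $\omega$ depends only on the product of its inputs.

\para{The linearised gluing rule.}\label{linear}
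Suppose that the mixed classes of $\Omega$ vanish in all degrees below some $d>0$. Let $\Theta$ be the degree $d$ part of $\Omega$ on mixed inputs, and zero on the other inputs. Restrict a mixed class to a separating boundary divisor, and decompose $\eta^{-1}$ according to the two factors. In each term at least one vertex is mixed. In total degree $d$, that vertex must carry the whole degree. So, on mixed inputs, the pull-backs of $\Theta_{g,n}$ under the two kinds of gluing map are the contractions of
\begin{equation}\label{leibniz}
\Theta_{g-1,n+2}\qquad\text{and}\qquad\Theta_{g',n'+1}\otimes\omega_{g'',n''+1}+\omega_{g',n'+1}\otimes\Theta_{g'',n''+1}.
\end{equation}
For integral $d$, let $\theta=\int_{\Mb_{0,d+3}}\Theta_{0,d+3}$, a symmetric form in $d+3$ variables. Define the \emph{obstruction}
\[
o_d(b,a)=\theta(b,a,e,\dots,e),\qquad b\in A_2,\quad a\in A_1.
\]
For half-integral $d$, put $o_d=0$.

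\begin{proposition}\label{obstruction}
If $o_d=0$, then $\Theta=0$.
\end{proposition}

\begin{proof}
\emph{Genus zero.} The Chow ring of $\Mb_{0,n}$ equals its cohomology ring, and is generated by the boundary divisors \cite{Ke}. So we may take $d$ integral. Pair $\Theta_{0,d+4}$ with the linear equivalence $(12|34)\sim(13|24)$ between sums of boundary divisors. By \eqref{leibniz}, only the divisors with a factor $\Mb_{0,3}$ contribute. We obtain
\[
\theta(v_1v_2,v_3,v_4,\mathbf x)+\theta(v_1,v_2,v_3v_4,\mathbf x)=\theta(v_1v_3,v_2,v_4,\mathbf x)+\theta(v_1,v_3,v_2v_4,\mathbf x)
\]
whenever $(v_1,\dots,v_4,\mathbf x)$ is mixed. Let $a,a'\in A_1$ and $b,b'\in A_2$. The choices $(a,e,b,b')$ and $(a,e,a',b)$ for the $v_i$ give
\[
\theta(a,b,b',\mathbf x)=-\theta(a,e,bb',\mathbf x),\qquad\theta(a,a',b,\mathbf x)=\theta(aa',e,b,\mathbf x).
\]
The first identity reduces any mixed list to one with a single entry from $A_2$. The second then reduces it to the form $(b,a,e,\dots,e)$. Hence $\theta=0$, and $\Theta_{0,n}=0$ for $n\le d+3$. For larger $n$, induction and \eqref{leibniz} show that $\Theta_{0,n}$ vanishes on every boundary divisor. Its degree is less than $n-3$, so it vanishes by Poincar\'e duality.

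\emph{Higher genus.} Let $g\ge1$, and assume that $\Theta$ vanishes in lower genus. Take a mixed list $a_1,\dots,a_n$, with $a_1\in A_1$ and $a_2\in A_2$, and put
\[
u_m=\Theta_{g,n+m}(a_1,\dots,a_n,e,\dots,e).
\]
We check the conditions of Proposition~\ref{criterion}. Condition (a) follows from \eqref{leibniz} and the induction hypothesis. Since $\Theta$ vanishes in genus zero, the restriction of $u_m$ to $D_S$ is pulled back from the genus $g$ factor. There it is the value of $\Theta$ on the inputs outside $S$ and on the product of the inputs in $S$. This product is zero if $S\ni2,n+m$, because $a_2e=0$; this gives (b). If $S\ni1,n+m$, the product is unchanged when the last $e$ is omitted, because $a_1e=a_1$. This gives (c), including the case $|S|=2$, where $D_S$ is a section of $\pi$. Thus $u_0=0$.
\end{proof}

\begin{lemma}\label{variation}
In the situation of \S\ref{linear}, let $R=\Id+rz^d+\cdots\in\Sp(A)$. Then $R\Omega$ agrees with $\Omega$ in degrees below $d$, and its obstruction is $o_d(b,a)-\eta(rb,a)$.
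\end{lemma}

\begin{proof}
The first claim is clear from \S\ref{actions}. In degree $d$, the difference $R\Omega-\Omega$ consists of the leg terms $-\psi_i^d\,\omega(\dots,ra_i,\dots)$ and of one-edge graphs with $\omega$ at the vertices. Evaluate this on $\Mb_{0,d+3}$ at $(b,a,e,\dots,e)$. In a one-edge graph, the vertex carrying $b$ also carries an input from $A_1$, so the term is zero. Every leg term except that of $b$ vanishes for the same reason. The remaining term is $-\psi_1^d\,\eta(rb,a)$, and $\int\psi_1^d=1$.
\end{proof}

\para{Proof of Theorem~1.}\label{recursion}
Suppose that the mixed classes vanish below degree $d$. If $d$ is half-integral, they also vanish in degree $d$, by Proposition~\ref{obstruction}. If $d$ is integral, there is a unique $r_d\in\mathrm{End}(A)$ which maps each factor into the other and satisfies
\[
\eta(r_db,a)=o_d(b,a),\qquad r_d^*=(-1)^{d+1}r_d.
\]
Then $\exp(r_dz^d)\in\Sp(A)$. Replace $\Omega$ by $\exp(r_dz^d)\,\Omega$. By Lemma~\ref{variation} and Proposition~\ref{obstruction}, the mixed classes now vanish in degree $d$ too. The product
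\[
R^{-1}=\cdots\exp(r_2z^2)\exp(r_1z)
\]
converges $z$-adically, and $R^{-1}\Omega$ is split. Each $r_d$ is computed from genus zero classes. If $\Omega$ is split in genus zero, all the $r_d$ vanish, which proves (iii).

For uniqueness, suppose that $\Omega$ and $R\Omega$ are both split. We show that $R$ is block-diagonal. Block-diagonal elements act on a direct sum factor by factor, so they preserve split theories. Assume inductively that $R=(\Id+rz^d+\cdots)R'$, with $R'\in\Sp(A_1)\times\Sp(A_2)$. Lemma~\ref{variation}, applied to $R'\Omega$, gives $\eta(rb,a)=0$. Since $r^*=\pm r$, the operator $r$ is block-diagonal, and we can absorb $\exp(rz^d)$ into $R'$. This completes the induction.

For $s$ factors, (i) follows by splitting off one factor at a time. Uniqueness and (iii) follow from the case of two factors, applied to each $A_i$ and its complement. \qed

\section{Rank one theories}

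From now on $\Lambda=\bC$. A theory on $A=\bC\cdot\one$ has the form
\[
\Omega_{g,n}(\one,\dots,\one)=\eta(\one,\one)^{1-g}\exp(\gamma_{g,n}),
\]
with $\frS_n$-invariant classes $\gamma_{g,n}$ of positive integral degrees. The gluing rules say that the system $\gamma$ is \emph{primitive}: it pulls back to $\gamma_{g-1,n+2}$ and to $\gamma_{g',n'+1}+\gamma_{g'',n''+1}$. Examples are the classes $\kappa_d$ and the components $\ch_d\bE$ of the Chern character of the Hodge bundle. The latter vanish for even $d>0$. The following is the Chow version of a conjecture of Manin and Zograf \cite{MZ}.

\begin{theorem}\label{primitive}
In the Chow ring, as in cohomology, every primitive system of degree $d>0$ is a linear combination of $\kappa_d$ and $\ch_d\bE$.
\end{theorem}

This section reduces the theorem to a vanishing statement, proved in \S\ref{cyclic}.

\begin{lemma}\label{flat}
If a primitive system $\gamma$ vanishes in genus zero, then it is compatible with pull-back under the forgetful maps. For $g\ge2$, it comes from a class $\gamma_g$ on $\Mb_g$.
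\end{lemma}

\begin{proof}
We use induction on $g\ge1$. Let $n\ge2$, let $\varphi$ forget the point $2$, and put
\[
u_m=\gamma_{g,n+m}-\varphi^*\gamma_{g,n+m-1}.
\]
Condition (a) of Proposition~\ref{criterion} holds by primitivity and induction. For a set $I$ of markings which meets $S$, pull $\gamma$ back from $\Mb_{g,I}$ and restrict it to $D_S$. Since $\gamma$ vanishes in genus zero, the result is the class $\gamma$ of the genus $g$ part, marked by $I\setminus S$ and the node. It thus depends only on $I\setminus S$. This gives (b) and (c). So $u_0=0$, which is the first claim.

Let $g\ge2$, and consider the forgetful maps $\pi:\Mb_{g,1}\to\Mb_g$ and $\pi_1,\pi_2:\Mb_{g,2}\to\Mb_{g,1}$. We have $\pi^*\pi_*=\pi_{1*}\pi_2^*$, and $\pi_1^*\gamma_{g,1}=\pi_2^*\gamma_{g,1}$. Hence $\pi^*\pi_*(\psi\,\gamma_{g,1})=(2g-2)\gamma_{g,1}$.
\end{proof}

The classes $\gamma_g$ satisfy the gluing rules as well, because forgetful pull-backs are injective.

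\para{Reduction to homologically trivial classes.}\label{reduction}
Let $\gamma$ be primitive of degree $d$. Since $\int_{\Mb_{0,d+3}}\kappa_d=1$, we can subtract a multiple of $\kappa_d$ to arrange that $\gamma_{0,d+3}=0$. Then $\gamma$ vanishes in genus zero, by the induction on $n$ used in Proposition~\ref{obstruction}. By Lemma~\ref{flat}, $\exp\gamma$ has a flat unit.

Teleman proved that, in cohomology, a rank one theory with flat unit is $\omega$ times the exponential of a linear combination of the $\ch_j\bE$ \cite[Proposition~8.10]{T}. This gives Theorem~\ref{primitive} in cohomology. In the Chow ring, it lets us subtract a multiple of $\ch_d\bE$ and assume that $\gamma$ is \emph{homologically trivial}. Then $\gamma$ also vanishes in genus one, since the cycle map is injective on $\Mb_{1,1}$. We must show that $\gamma_g=0$ for $g\ge2$.

\section{Primitive classes on branched covers}

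In this section, $\gamma$ is a primitive system of Chow classes of degree $d$ which vanishes in genus $0$ and $1$. We show that its value on a family of branched covers is given by a formula in the local monodromies.

For a family $X\to W$ of nodal curves, let $\gamma(X)$ be the sum, over the connected components of genus $g\ge2$, of the pull-backs of $\gamma_g$ under stabilisation. Suppose that $W$ is integral. After an alteration of $W$, the normalised irreducible components of the geometric generic fibre extend to nodal families $X_i$. Primitivity and Lemma~\ref{flat} then give
\begin{equation}\label{additive}
\gamma(X)\cap[W]=\sum\nolimits_i\gamma(X_i)\cap[W].
\end{equation}

\para{Admissible covers.}\label{covers}
Fix $k\ge2$ and $b\ge3$. Let $\cH$ be the stack of admissible $\frS_k$-covers $\tilde C\to P$ of stable $b$-pointed curves of genus zero. The covers may be disconnected, and any monodromy, including the trivial one, is allowed at a marking. By \cite{ACV}, $\cH$ is a smooth proper Deligne--Mumford stack, flat and quasi-finite over $\Mb_{0,b}$. Near a node with monodromy of order $\rho$, the cover is induced from
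\[
\{uv=s\}\longrightarrow\{u'v'=s^\rho\},\qquad u'=u^\rho,\quad v'=v^\rho,
\]
where $s$ is an \'etale coordinate on $\cH$. We write $\tilde C\to P\to\cH$ for the universal family, and $x:C=\tilde C/\frS_{k-1}\to P$ for the associated cover of degree $k$.

Let $\mu$ run over the conjugacy classes of $\frS_k$. A boundary divisor $D_I$ of $\Mb_{0,b}$ is labelled by an unordered partition $I\sqcup I^c$ of the markings. It pulls back to a sum $\sum_\mu D_{I,\mu}$ of disjoint Cartier divisors on $\cH$, sorted by the monodromy at the node. Let $\psi,\psi'$ be the cotangent classes of $P$ at that node. Let $\mu_i$ be the monodromy at the $i$th marking, a locally constant function on $\cH$.

\begin{proposition}\label{locality}
There are constants $c_\mu$ and symmetric homogeneous polynomials $Q_\mu$ of degree $d-1$, vanishing for the trivial class $\mu$, such that
\begin{equation}\label{formula}
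\gamma(C)=\sum_i c_{\mu_i}\psi_i^d+\sum_{I,\mu}Q_\mu(\psi,\psi')\cap[D_{I,\mu}]\qquad\text{in }\CH^d(\cH).
\end{equation}
\end{proposition}

The $c_\mu$ and $Q_\mu$ may depend on $k$ and $b$. What matters is that they are the same for all $I$ and on all components of $\cH$. The proof occupies the rest of the section.

\para{Germs.}\label{germs}
The \emph{germ} at a point $a\in P$ is the completion at $a$ of the fibre of $P$, together with its $\frS_k$-cover and its marking, if there is one. Its isomorphism type $\tau$ is ordinary (smooth and unmarked), marked with monodromy $\mu$, or nodal with monodromy $\mu$. The points of type $\tau$ form a smooth substack $P_\tau$. It is open for the ordinary type, and closed for the others, which we call \emph{special}.

Let $\cG_\tau$ be the automorphism group of the germ, truncated at a sufficiently high order. The germs along $P_\tau$ define a $\cG_\tau$-torsor on it. The group $\cG_\tau$ acts on the tangent lines to the branches of $P$, and the kernel has unipotent identity component. So $\CH^\bullet(B\cG_\tau)$ consists of the polynomials in the cotangent class or, at a node, of the symmetric polynomials in the two cotangent classes \cite{EG}. (The branches can be exchanged, since every permutation is conjugate to its inverse.)

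An isomorphism between the germs at $a$ and $a'$ \emph{extends to families}, in the following sense. There is a smooth variety $\cH_1$ with two smooth maps to $\cH$, such that the two pulled-back families are isomorphic over \'etale neighbourhoods of $a$ and $a'$, by an isomorphism agreeing with the given one to any prescribed order. At smooth points this is clear, as the families are locally constant. At a node, let $f\in\bC[u^\rho]$ and $g\in\bC[v^\rho]$ be invertible at $0$. The change $u\mapsto uf$, $v\mapsto vg$ on the two branches extends as
\[
(u,v,s)\mapsto\big(u f\,g(0)/g,\ v g\,f(0)/f,\ f(0)g(0)\,s\big).
\]

\para{The cycle of tails.}\label{tails}
Let $Y$ be a smooth variety or Deligne--Mumford stack, treated one component at a time. Let $t:Y\to\bA^1$ be a smooth function, with zero fibre $Y_0$. Let $P_Y\to Y$ be a projective family of nodal curves and $X\to P_Y$ a finite flat cover. Assume that the generic fibre of $X\to Y$ is smooth, and that the cover is \'etale at the generic points of every fibre over $Y_0$.

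By stable reduction for maps, there are an alteration $p:Y'\to Y$, with $Y'$ a normal variety, and a nodal family $X'\to Y'$ with a map to $X\times_YY'$ which is an isomorphism on the generic fibre. Write $\mathrm{div}(t)=\sum m_WW$ on $Y'$. A \emph{tail} over $W$ is an irreducible component of the geometric generic fibre of $X'|_W$ which is contracted to a point of $P_Y$. A tail of geometric genus $h\ge2$ defines a point of $P_{Y_0}\times\Mb_h$, by its position and its normalisation. Here $\Mb_h$ is the coarse space. Together, these tails form a zero-cycle over the generic point of $W$. Let $\Xi_{h,W}$ be the push-forward to $P_{Y_0}\times\Mb_h$ of its closure in $P_W\times\Mb_h$, and put
\[
\Xi_h=\frac1{\deg p}\sum_Wm_W\,\Xi_{h,W}.
\]
This is an effective rational cycle of dimension $\dim Y_0$.

\begin{lemma}\label{taillocal}
The cycle $\Xi_h$ is independent of the choices, and commutes with smooth base change in $Y$. If two covers over the same $(Y,t)$ become isomorphic on a common \'etale chart $U$ of their base curves, then their cycles agree on $U_0\times\Mb_h$.
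\end{lemma}

\begin{proof}
First fix $Y'$, common to the two covers. Over the discrete valuation ring of $W$, a nodal model is a surface with only rational double points. Two such models are birational over $U$, and a common resolution adds only rational curves to either. So their tails of positive genus over $U$ are the same. This proves the last claim, and independence of $X'$.

Next let $Y''\to Y'$ be a further alteration, and pull back $X'$. If a component of $\mathrm{div}(t)$ on $Y''$ has image of smaller dimension in $Y'$, its tails are pulled back from that image, and their cycle pushes forward to zero. The other components reproduce $\Xi_h$, because $\mathrm{div}(t)$ pushes forward to $\deg(Y''/Y')\,\mathrm{div}(t)$. Finally, all the choices can be pulled back along a smooth map.
\end{proof}

For a cycle $\Xi$ on a product with $\Mb_h$, write $\langle\Xi\rangle$ for the push-forward of $\gamma_h\cap\Xi$ to the other factor.

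\para{A pencil of spectral curves.}\label{pencil}
Let $K_{\log}$ be the log canonical bundle of $P\to\cH$. It is relatively ample. For $m>0$, put
\[
L=K_{\log}^{m},\qquad\cS=x_*x^*L\oplus L\oplus L^2\oplus\dots\oplus L^k.
\]
A section of $\cS$ is a pair $(y,G)$. Here $y$ is a section of $x^*L$ on $C$, which gives $k$ sections $y_1,\dots,y_k$ on $\tilde C$. We regard $G$ as a polynomial $G_1w^{k-1}+\dots+G_k$ in the fibre coordinate $w$ of $L$. The characteristic polynomial $F_y=\prod_i(w-y_i)$ has coefficients on $P$. Let $\Delta_y$ be its discriminant.

We fix a large integer $\ell$, to be specified shortly, and put $N=5\ell$. We then take $m$ so large that, on every fibre, $\cS$ has no higher cohomology, and its sections surject onto the space of $N$-jets $\cS/\mathfrak m_a^{N+1}\cS$ at every point $a$. Let $B\to\cH$ be the vector bundle of fibrewise sections of $\cS$. Let $B^\circ\subset B$ be the open set on which the zero scheme of $\Delta_y$ has length at most $\ell$ at every point of the curve.

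Outside $B^\circ$, some $y_i-y_j$ with $i\ne j$ vanishes to order greater than $\ell/2k^2$ on some branch of $\tilde C$. At a given point, this imposes at least $\lfloor\ell/(2k^2k!)\rfloor$ independent linear conditions on $y$, since at least one in every $k!$ consecutive Taylor coefficients of $y_i-y_j$ is free. The point moves in one dimension. So we can choose $\ell$, independently of $m$, such that $B\setminus B^\circ$ has codimension greater than $d+1$ in every fibre. In the degrees we use, pull-back to $B^\circ$ then leaves the Chow groups of $\cH$, $P$ and $P_\tau$ unchanged, and we identify them.

Apply \S\ref{tails} to $Y=B^\circ\times\bA^1$ and to the spectral curves
\[
X=\{F_y+tG=0\}
\]
in the total space of $L$. The generic one is smooth, by Bertini's theorem. We obtain cycles $\Xi_h$ on $P_{B^\circ}\times\Mb_h$. Let $f:P\to\cH$ be the projection.

\begin{lemma}\label{specialise}
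The class $\gamma(C)+\sum_hf_*\langle\Xi_h\rangle\in\CH^d(\cH)$ is pulled back from $\Mb_{0,b}$.
\end{lemma}

\begin{proof}
The class $\alpha=p_*(\gamma(X')\cap[Y'])/\deg p\in\CH^d(Y)$ is independent of the alteration and of the model. Let $V\to\Mb_{0,b}$ be the vector bundle of all monic polynomials of degree $k$ on $L$. The same construction gives a class on $V$, which must be pulled back from $\Mb_{0,b}$. Over $t\ne0$, the map $F_y+tG:Y\to V$ is flat, so $\alpha$ is the pull-back of that class there. Restriction to $t\ne0$ is an isomorphism on Chow groups. Hence $\alpha$ comes from $\Mb_{0,b}$.

The restriction of $\alpha$ to $t=0$ is $\sum_Wm_W\,p_*(\gamma(X')\cap[W])/\deg p$. Expand each term by \eqref{additive}. The tails contribute $\sum_hf_*\langle\Xi_h\rangle$. Since $\Delta_y$ has isolated zeros, the remaining components map birationally onto the components of $\{F_y=0\}$, and so do the components of $C$. By \eqref{additive} for $C$, they contribute $\gamma(C)\cap[W]$ for each $W$, and $\gamma(C)$ in total.
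\end{proof}

\para{Finite determinacy.}
Write $\Xi_h=\sum_\tau\Xi_h^\tau$, sorting the components by the stratum $P_\tau$ below their generic point. The \emph{multiplicity} of an effective cycle at a point is the weighted sum of the multiplicities of its components there. It is preserved by smooth pull-back.

\begin{lemma}\label{determinacy}
Let $(\beta,a)$ and $(\beta',a')$ be points of $P_{B^\circ}$. Suppose that an isomorphism between the germs at $a$ and $a'$ carries the $N$-jet of $\beta$ to that of $\beta'$. Then $\Xi_h^\tau$ has the same multiplicity at $(\beta,a,\xi)$ and at $(\beta',a',\xi)$, for every $\xi\in\Mb_h$.
\end{lemma}

\begin{proof}
Write $\beta=(y,G)$ and $\beta'=(y',G')$. We may assume that $\Delta_y(a)=0$; otherwise both spectral covers are \'etale near the given points, and both cycles are empty there. Extend the isomorphism to families over $\cH_1$, as in \S\ref{germs}, and trivialise $L$ near $a$. Let $B_1,B_1'$ be the two pull-backs of $B^\circ$. We work over the henselisation of $B_1\times_{\cH_1}B_1'\times\bA^1$ at $(\beta,\beta',0)$; all constructions spread out to an \'etale neighbourhood.

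Let $\cO$ be the henselian local ring of the base curve at $a$, and $\cO_C$ the finite $\cO$-algebra of the cover $C$. Put $F_t=F_y+tG$ and $F_t'=F_{y'}+tG'$, and let $\Delta_t$ be the discriminant of $F_t$. It is not a zero-divisor on the closed fibre. So $\cO_C/\Delta_0^4$ and $\cO/\Delta_t^3$ are finite free modules over the parameter ring.

First impose the equations
\begin{equation}\label{eqone}
y-y'=0\quad\text{in }\cO_C/\Delta_0^4.
\end{equation}
They imply $F_y\equiv F_{y'}\bmod\Delta_0^4$. Since $\Delta_0\equiv\Delta_t\bmod t$, we have $\Delta_0^4\in(\Delta_t^3,t^2)$. Hence $F_y-F_{y'}=t^2\varrho$ in $(\cO/\Delta_t^3)^k$, for some $\varrho$. Now impose also
\begin{equation}\label{eqtwo}
G-G'+t\varrho=0\quad\text{in }(\cO/\Delta_t^3)^k,
\end{equation}
and call the resulting locus $Z$. On $Z$ we have $F_t\equiv F_t'\bmod\Delta_t^3$.

We claim that both projections $Z\to B_1\times\bA^1$ and $Z\to B_1'\times\bA^1$ are smooth at $(\beta,\beta',0)$. On the closed fibre $\mathfrak m_a^{N}\subset(\Delta_0^5)$, so $y-y'$ and $G-G'$ are divisible by $\Delta_0^5$ there. In particular, the point lies on $Z$. With the other variables fixed, the differential of \eqref{eqone} and \eqref{eqtwo} in $(y',G')$ is, up to sign, reduction of the two variations modulo $\Delta_0^4$ and $\Delta_0^3$. It is surjective, by the choice of $m$. The differential in $(y,G)$ is given by the same rule. Indeed, the ideals also move with $y$, but this contributes nothing, since $\Delta_0^5$ is divisible by $(\Delta_0+\epsilon\dot\Delta)^4$ when $\epsilon^2=0$. This proves the claim.

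Next, the two spectral covers over $Z$ are isomorphic near $a$. In $\cO[w]/F_t$ we can write $\Delta_t=\nu\,\partial_wF_t$ and $F_t'(w)=\Delta_t^3\,\lambda$. By Taylor's formula,
\[
F_t'(w+\Delta_t^2\nu z)=\Delta_t^3\big(\lambda+z+\Delta_t\,\phi(z)\big)
\]
for a polynomial $\phi$. The last factor has a root $z$, by Hensel's lemma. So $F_t'$ has a root congruent to $w$ modulo $\Delta_t$. The resulting map $\cO[w]/F_t'\to\cO[w]/F_t$ is onto by Nakayama's lemma, and is an isomorphism because both sides are free of rank $k$.

By Lemma~\ref{taillocal}, the two smooth pull-backs of $\Xi_h$ agree near $a$. The identification preserves the types of points, so the same holds for each $\Xi_h^\tau$.
\end{proof}

\begin{lemma}\label{descent}
Let $K$ be a representation of $\cG_\tau$. Let $E$ be a vector bundle on $P_\tau$ which surjects onto the bundle associated with $K$, and let $E^\circ\subset E$ be open. Let $\Xi$ be an effective cycle on $E^\circ\times\Mb_h$ whose multiplicity at a point depends only on the image of that point in $[K/\cG_\tau]\times\Mb_h$. Then $\Xi$ is pulled back from an invariant cycle on $K\times\Mb_h$, and $\langle\Xi\rangle$ is pulled back from $\CH^\bullet(B\cG_\tau)$.
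\end{lemma}

\begin{proof}
The map $E^\circ\times\Mb_h\to[K/\cG_\tau]\times\Mb_h$ is smooth, hence open. The support of $\Xi$ is a union of fibres, so it is the preimage of a closed subset of the image. The coefficient of a component is the multiplicity at its general point. Components lying over the same component downstairs therefore have equal coefficients. So $\Xi$ descends to the open image, and we take the closure. Finally, $\langle\,\cdot\,\rangle$ commutes with flat pull-back, and $\CH^\bullet[K/\cG_\tau]=\CH^\bullet(B\cG_\tau)$.
\end{proof}

The reduced preimage $\tilde C_\tau$ of $P_\tau$ is the finite \'etale cover associated with a finite $\cG_\tau$-set. The same proof applies on $\tilde C_\tau$, with $K$ an equivariant vector bundle over that set. It shows that the push-forward of $\langle\Xi\rangle$ to $P_\tau$ comes from $\CH^\bullet(B\cG_\tau)$.

Call a class in $\CH^d(\cH)$ \emph{standard} if it is the sum of a class from $\Mb_{0,b}$ and of an expression as on the right of \eqref{formula}, with no condition at the trivial class $\mu$. For special $\tau$, a class on $P_\tau$ coming from $B\cG_\tau$ has standard push-forward. By Lemmas~\ref{determinacy} and~\ref{descent}, $f_*\langle\Xi_h^\tau\rangle$ is thus standard for special $\tau$. For the ordinary type, we must also control the closure of the cycle at the markings and nodes.

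\begin{lemma}\label{ordinary}
The class $f_*\langle\Xi_h^{\mathrm{ord}}\rangle$ is standard.
\end{lemma}

\begin{proof}
Let $K$ be the space of $N$-jets of $\cS$ at an ordinary point. By Lemmas~\ref{determinacy} and~\ref{descent}, $\Xi_h^{\mathrm{ord}}$ is the closure of the pull-back of an invariant cycle $W$ on $K\times\Mb_h$.

We work on $\tilde C$, where the sheets of $C$ are ordered. Its fibres are marked by the points above the markings of $P$, and their log canonical bundle is the pull-back of $K_{\log}$. Given $c\in\tilde C$, add $c$ to its fibre as a new marking and stabilise \cite{Kn}. This construction is \'etale local. It makes $c$ a smooth point, distinct from the old markings, near which $K_{\log}$ pulls back to the canonical bundle. Taking the $N$-jets of $y_1,\dots,y_k,G_1,\dots,G_k$ at the new point gives a linear map
\[
\mathrm{ev}:E=B\times_\cH\tilde C\longrightarrow J.
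\]
Here $J$ is a vector bundle on all of $\tilde C$, with fibre $K$, associated with the group of coordinate changes of a disc. So $W$ defines a cycle $W_J$ on $J\times\Mb_h$, and $\langle W_J\rangle$ is a constant multiple of $c_1(K_{\log})^{d+1}$. Its push-forward to $\cH$ is a multiple of the class $\kappa_d$ of $\Mb_{0,b}$.

Let $\cJ$ be the pull-back to $\tilde C$ of the sheaf of relative principal parts of order $N$ of $\cS$. This is a coherent sheaf whose fibre over $a\in P$ is the space of $N$-jets at $a$. The map $\mathrm{ev}$ factors as a surjection $E\to\cJ$ followed by a map $\cJ\to J$. The second map is defined \'etale locally, and is an isomorphism at ordinary points.

Consider the map
\[
(E\oplus J)\times\bA^1\to J,\qquad(v,j,t)\mapsto\mathrm{ev}(v)+tj.
\]
Pull back $W_J$ over $t\ne0$, and let $\cW$ be the closure. Its fibres $\cW_0$ and $\cW_1$ are rationally equivalent, and $\langle\cW_1\rangle=\langle W_J\rangle$. Over ordinary points, the map is smooth for each value of $t$. Therefore
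\[
\cW_0=\cW_0^{\mathrm{ord}}+\sum_{\tau\ \mathrm{special}}\cW_0^\tau,
\]
where $\cW_0^\tau$ is effective and lies over $\tilde C_\tau$, while $\cW_0^{\mathrm{ord}}$ is the closure of $\mathrm{ev}^*W_J$ from the ordinary locus. The push-forward of $\langle\cW_0^{\mathrm{ord}}\rangle$ to $\cH$ is $k!\,f_*\langle\Xi_h^{\mathrm{ord}}\rangle$. So it suffices to show that Lemma~\ref{descent} applies to each $\cW_0^\tau$, for the surjection $E\oplus J\to\cJ\oplus J$ along $\tilde C_\tau$.

Take points $(v,j)$ and $(v',j')$ whose images in $\cJ\oplus J$ correspond under an isomorphism of germs. Extend it to families. On the common neighbourhood we have two bundles $E,E'$ surjecting onto the same sheaf $\cJ$. Since $v$ and $v'$ have the same image in the fibre of $\cJ$, they extend to local sections with the same image in $\cJ$. Choose a free sheaf $E''$ surjecting onto the fibre product of sheaves $E\times_\cJ E'$. Then $E''\to E$ and $E''\to E'$ are surjective and compatible with $\mathrm{ev}$, and some point of $E''$ maps to both $v$ and $v'$. The two smooth pull-backs of $\cW$ to $(E''\oplus J)\times\bA^1\times\Mb_h$ thus coincide. Hence so do those of $\cW_0^\tau$, and the multiplicities agree as required.
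\end{proof}

\begin{proof}[Proof of Proposition~\ref{locality}]
Every $f_*\langle\Xi_h^\tau\rangle$ is standard. By Lemma~\ref{specialise}, so is $\gamma(C)$. On the component of trivial covers, $\gamma(C)=0$. This gives a relation on $\Mb_{0,b}$. Subtracting its pull-back to $\cH$ removes the term from $\Mb_{0,b}$, and makes $c_\mu$ and $Q_\mu$ vanish for trivial $\mu$.
\end{proof}

\section{Classification}

We now determine the coefficients in \eqref{formula} for a homologically trivial class, and deduce the remaining results.

\para{Cyclic covers: proof of Theorem~\ref{primitive}.}\label{cyclic}
Let $\gamma$ be homologically trivial, as in \S\ref{reduction}, and take $b\ge2d+6$. Fix $\sigma\in\frS_k$, of order $\rho$. For $a\in\bZ/\rho$, write $c(a)$ and $Q(a)$ for the coefficients in \eqref{formula} at the class of $\sigma^a$.

Given weights $a_1,\dots,a_b\in\bZ/\rho$ with sum zero, consider the stack of admissible cyclic covers with monodromies $\sigma^{a_i}$. It maps to $\cH$, and its coarse space is $\Mb_{0,b}$. Its cycle map is therefore injective, and $\gamma(C)$ vanishes on it. Writing $a_I=\sum_{i\in I}a_i$, we obtain
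\begin{equation}\label{test}
\sum_ic(a_i)\,\psi_i^d+\sum_IQ(a_I)(\psi,\psi')\cap[D_I]=0\qquad\text{on }\Mb_{0,b}.
\end{equation}

Restrict this to a divisor $D_I$ whose two factors have dimension at least $d$. The term indexed by $I$ gives $-(\psi+\psi')Q(a_I)$. Every other term is pulled back from one of the factors. The monomials $\psi^i\psi'^{\,d-i}$ are non-zero and lie in distinct K\"unneth components. So $(\psi+\psi')Q(a_I)$ has no monomial involving both variables. As $a_I$ is arbitrary and $Q$ is symmetric,
\[
(\psi+\psi')\,Q(a)=q(a)\,(\psi^d+\psi'^{\,d})
\]
for a function $q$ on $\bZ/\rho$ with $q(0)=0$ and $q(-a)=q(a)$. If $d$ is even, setting $\psi'=-\psi$ gives $q=0$.

Let $d$ be odd. Embed $\Mb_{0,d+3}$ in $\Mb_{0,b}$ by attaching at each point a fixed smooth rational tail with at least two markings. The total weights $x_1,\dots,x_{d+3}$ of the tails are arbitrary, subject to having sum zero. Integrate \eqref{test} over this subvariety. The classes $\psi_i$ restrict to zero. The node of the $j$th tail contributes $-q(x_j)$. A boundary divisor $J\sqcup J^c$ of $\Mb_{0,d+3}$ has a factor of dimension $|J|-2$, and contributes $(-1)^{|J|}q(x_J)$. The other divisors miss the subvariety. Labelling each partition by the part which omits $d+3$, we get
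\[
\sum_{J\subset\{1,\dots,d+2\}}(-1)^{|J|}q(x_J)=0\qquad\text{for all }x_1,\dots,x_{d+2}\in\bZ/\rho.
\]
Thus $q$, as a linear form on the group algebra $\bC[\bZ/\rho]$, kills the $(d+2)$nd power of the augmentation ideal. That ideal equals its own square. So $q$ is constant, and hence zero.

In both cases $Q(a)=0$. With weights $(1,-1,0,\dots,0)$, equation \eqref{test} now reads $c(1)(\psi_1^d+\psi_2^d)=0$. The class in parentheses pairs positively with $\psi_1^{b-3-d}$, so $c(1)=0$. Since $\sigma$ was arbitrary, $\gamma(C)=0$ on all of $\cH$.

Given $g\ge2$, choose $k$ and $b$ so that some component of $\cH$ maps onto $\Mb_g$ through the family $C$. We can enlarge $b$ by adding unbranched markings. Pull-back along this surjection is injective on rational Chow groups, so $\gamma_g=0$. \qed

\para{Proof of Theorem~2.}
First let $A$ have rank one. Translation by $T=z\big(1-\exp(-\sum_{d>0} a_dz^d)\big)\one$ multiplies $\omega$ by $\exp\sum a_d\kappa_d$; see \cite[\S6]{T}. The group $\Sp(A)$ consists of the exponentials of odd series. By \S\ref{actions} and the projection formula, $\exp(cz^d)$ multiplies a theory by $\exp(c\,\nu_d)$, where
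\[
\nu_d=-\sum_i\psi_i^d+\frac12\,\iota_*\frac{\psi^d+\psi'^{\,d}}{\psi+\psi'}=\frac{(d+1)!}{B_{d+1}}\,\ch_d\bE-\kappa_d .
\]
Here $\iota$ is the union of the gluing maps with ordered branches, and $B_{d+1}$ is the Bernoulli number. The second equality is Mumford's formula \cite{M}, which holds in the Chow ring. For odd $d$, the systems $\kappa_d$ and $\ch_d\bE$ are independent in cohomology: only the first survives in genus zero, while $\ch_{2g-1}\bE$ is a non-zero multiple of $\lambda_g\lambda_{g-1}\ne0$ \cite{F}. By Theorem~\ref{primitive}, every rank one theory is therefore $RT\omega$ for a unique pair $(R,T)$.

For general semi-simple $A$, Theorem~1(i) and the rank one case give existence. Suppose that $RT\omega=R'T'\omega$. Both $T\omega$ and $T'\omega$ are split, so $R^{-1}R'$ is diagonal, by Theorem~1(ii). The rank one case then gives $R=R'$ and $T=T'$. Thus the same pairs classify theories in the Chow ring and in cohomology, compatibly with the cycle map.

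If the unit is flat, the identity $T=z(\one-R^{-1}\one)$ can be read in cohomology, where it is part of \cite[Theorem~2]{T}. The theory $RT\omega$ is then defined also for $n=0$ and has a flat unit \cite[\S2]{PPZ1}. Equality for $n=0$ follows by pulling back to $\Mb_{g,1}$. \qed

\para{Proof of Corollary~\ref{applications}.}
Part (i) combines Theorems~1 and~2.

For (ii), the $r$-spin cycles form a Chow-valued theory with flat unit, by work of Polishchuk and Vaintrob; see \cite[\S2.1]{P}. So does its shift along the last basis vector. The shifted theory is semi-simple, and each $r$-spin cycle is a graded component of one of its classes \cite{PPZ2}, \cite[\S2.2]{P}. By Theorem~2, these classes are given by $RT\omega$, which is tautological by construction.

For (iii), factorisation and propagation of vacua are isomorphisms of algebraic vector bundles. So the Chern characters of the Verlinde bundles form a Chow-valued theory with flat unit, whose algebra is the semi-simple fusion algebra. After multiplication by an exponential of $\lambda_1$, this theory is shown in \cite[\S3]{MOPPZ} to equal $R\omega$ in cohomology, for an explicit $R$; their formula is the expansion of this identity. By Theorem~2, it holds in the Chow ring. \qed

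\end{document}
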